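\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\yinv}{\mathcal{Y}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\ad}{ad}

\title{Positive Yamabe Invariants and Instantons on Infinite Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a connected sum of $S^2$-bundles over surfaces of positive genus and of products of a circle with $3$-manifolds of positive scalar curvature. Let $m$ be the largest order of a finite subgroup of $\pi_1(Z)$. We prove that the Yamabe invariant of $Z$ is at most $8\pi\sqrt{6/m}$, with equality when $m\ge3$. The proof uses an instanton of energy at most $1/m$ on an infinite cover of $Z$, and a harmonic spinor coupled to it.
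\end{abstract}
\maketitle

\section{Introduction}

The Yamabe invariant measures how large the scalar curvature of a closed manifold can be made at fixed volume. In dimension $4$, gauge theory has determined many of its negative values, but very few positive ones. This paper computes an infinite family of positive values, on manifolds with arbitrarily large $b_+$, by means of Yang--Mills instantons.

For a Riemannian $4$-manifold $(X,g)$ with scalar curvature $s$, put
\[
 Q(u):=\int_X\big(6|\nabla u|^2+su^2\big).
\]
When $X$ is closed, the Yamabe constant of $[g]$ and the Yamabe invariant of $X$ are
\[
 \yinv(X,[g]):=\inf_{u\ne0}\frac{Q(u)}{\|u\|_{L^4}^2},\qquad
 \yinv(X):=\sup_{[g]}\yinv(X,[g]).
\]
The invariant is positive exactly when $X$ carries a metric of positive scalar curvature, and Aubin's inequality gives $\yinv(X)\le\yinv(S^4)=8\sqrt6\,\pi$.

Kobayashi \cite{K} and Schoen \cite{S} showed that $\yinv(S^1\times S^3)=\yinv(S^4)$. LeBrun \cite{L} proved $\yinv(\CP^2)=12\sqrt2\,\pi$ with the Seiberg--Witten equations. Gursky and LeBrun \cite{GLe} reproved and extended this with harmonic $\Spin^c$ spinors. In dimension $3$, torsion in the fundamental group lowers the invariant. This was shown for $\R\mathrm P^3$ by Bray and Neves \cite{BN}, and for certain connected sums by Akutagawa and Neves \cite{AN}. Further spherical space forms have recently been treated with Poincar\'e--Einstein fillings \cite{Lo,MWYZ}.

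Ishida, Matsuo and Nakamura \cite{IMN} studied connected sums $Z$ of products $S^2\times\Sigma$ and $S^1\times Y$. They proved that summing with such a $Z$ does not change the Yamabe invariant of a minimal K\"ahler surface with $b_+\ge2$. Their argument rests on the fact that $b_+(Z)$ disappears for a suitable local coefficient system. We compute the Yamabe invariants of these manifolds $Z$ themselves when there is torsion in the fundamental group.

\begin{theorem}\label{thm:main}
Let $Z$ be a connected sum of finitely many closed oriented $4$-manifolds, each of one of the following two kinds:
\begin{enumerate}
\item an $S^2$-bundle over a closed oriented surface of positive genus;
\item $S^1\times Y$, where $Y$ is a closed oriented $3$-manifold that admits a metric of positive scalar curvature.
\end{enumerate}
Let $m$ be the largest order of a finite subgroup of $\pi_1(Z)$. If $m\ge3$, then
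\[
 \yinv(Z)=8\pi\sqrt{6/m}.
\]
\end{theorem}

For instance, $(S^2\times\Sigma_1)\#\cdots\#(S^2\times\Sigma_n)\#(S^1\times L(p,q))$ has Yamabe invariant $8\pi\sqrt{6/p}$ for all $p\ge3$, all $n$, and all positive genera. The lower bound in Theorem \ref{thm:main} follows from known surgery estimates. The substance is the upper bound, which needs no restriction on $m$.

\begin{theorem}\label{thm:upper}
With $Z$ and $m$ as in Theorem \ref{thm:main}, but $m$ arbitrary, $\yinv(Z)\le8\pi\sqrt{6/m}$.
\end{theorem}

There are three steps.
\begin{itemize}
\item A harmonic spinor coupled to an instanton bounds the Yamabe constant sharply by the energy of the instanton (Proposition \ref{prop:estimate}). This is a non-abelian form of the estimates of Hijazi \cite{H} and Gursky--LeBrun \cite{GLe}. A related inequality of Gursky, Kelleher and Streets \cite{GKS} contains the Weyl curvature, and ours does not.
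\item On a suitable infinite cover of $Z$, every non-flat instanton carries a harmonic spinor (Proposition \ref{prop:spinor}).
\item That cover carries a non-flat instanton of energy at most $1$ which is invariant under a group of order $m$ (Proposition \ref{prop:existence}). We obtain it from a one-dimensional moduli space on an orbifold, of the kind used by Fintushel--Stern \cite{FS} and Furuta \cite{F}.
\end{itemize}
The cover plays the part that the local system plays in \cite{IMN}. Self-dual harmonic forms on $Z$ obstruct the existence of instantons of small energy, whereas the intersection form of the cover vanishes.

These results fall short of the two problems in this area that we regard as central. We determine neither the Yamabe invariants of the rational surfaces nor those of long connected sums of simply connected surfaces of general type. The method does not allow summands $S^2\times S^2$ or $\CP^2$. For $m=2$ it gives in general only $38.9\le\yinv(Z)\le8\sqrt3\,\pi\approx43.53$.

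\section{Instantons and a curvature estimate}

\subsection{Conventions}
Let $A$ be a connection on an $\SU(2)$-bundle $E$ over an oriented Riemannian $4$-manifold or orbifold. In an orthonormal frame, set
\[
 |F_A|^2:=-\sum_{i<j}\tr(F_{ij}^2),\qquad \kappa(A):=\frac1{8\pi^2}\int|F_A|^2 .
\]
We call $\kappa(A)$ the energy. An \emph{instanton} is an anti-self-dual connection of finite energy. For an instanton, $\kappa(A)=\frac1{8\pi^2}\int\tr(F_A\wedge F_A)$.

We use the following facts from \cite{DK}.
\begin{itemize}
\item A non-flat instanton on $\R^4$ has positive integral energy. Those of energy $1$ are the translates and dilates of the \emph{standard instanton}, the Levi-Civita connection on the spinor bundle $S^-$ of the round $S^4$.
\item If an instanton has small energy on a ball, then on a smaller ball it has a connection matrix whose $C^k$-norm is at most $C_k\|F_A\|_{L^2}$.
\end{itemize}
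The second fact shows that $|F_A|\to0$ at infinity for every instanton on a covering space of a closed manifold.

On a spin manifold with spinor bundle $S=S^+\oplus S^-$, the Dirac operator $D_A$ on $S\otimes E$ satisfies
\begin{equation}\label{eq:weitz}
 D_A^2=\nabla_A^*\nabla_A+\frac s4+\mathcal F_A,\qquad \mathcal F_A:=\sum_{i<j}e_ie_j\otimes F_{ij}.
\end{equation}
We write $\Delta=\operatorname{div}\nabla$.

\subsection{The curvature estimate}

\begin{lemma}\label{lem:kato}
Let $A$ be anti-self-dual and let $D_A\psi=0$. Then $v:=|\psi|^{2/3}$ satisfies
\[
 -6\Delta v+sv\le4\sqrt3\,|F_A|\,v
\]
wherever $\psi\ne0$.
\end{lemma}

\begin{proof}
Write $F_A=\sum_{a=1}^3\omega_a\otimes f_a$, where the $\omega_a$ are orthogonal anti-self-dual forms of length $\sqrt2$. Put $|f|^2=-\tr f^2$ for $f\in\mathfrak{su}(2)$, so that $|F_A|^2=2\sum|f_a|^2$. Clifford multiplication by $\omega_a$ has operator norm $2$, and $f_a$ has operator norm $|f_a|/\sqrt2$. Hence
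\[
 \|\mathcal F_A\|_{\mathrm{op}}\le\sqrt2\sum_a|f_a|\le\sqrt3\,|F_A|.
\]
At a given point, choose the frame so that $\nabla|\psi|$ is a multiple of $e_1$. The Dirac equation gives $|\nabla_1\psi|^2\le3\sum_{j>1}|\nabla_j\psi|^2$, and therefore $|\nabla_A\psi|^2\ge\frac43|\nabla|\psi||^2$. By \eqref{eq:weitz},
\[
 \Delta|\psi|-\frac{|\nabla|\psi||^2}{3|\psi|}\ge\Big(\frac s4-\sqrt3\,|F_A|\Big)|\psi|.
\]
The left side equals $\frac32|\psi|^{1/3}\Delta v$, and the claim follows.
\end{proof}

The next proof pushes a test function down from a cover, as in Aubin's lemma (cf.\ \cite{AN}).

\begin{proposition}\label{prop:estimate}
Let $(X,g)$ be a closed oriented $4$-manifold with $s>0$. Let $\pi\colon\hX\to X$ be a regular cover with $\hX$ spin, and let $\Gamma$ be a finite group of deck transformations. Let $A$ be an instanton on $\hX$ such that $|F_A|$ is $\Gamma$-invariant. If $D_A$ has non-trivial $L^2$-kernel, then
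\[
 \yinv(X,[g])\le8\pi\sqrt{6\,\kappa(A)/|\Gamma|}.
\]
\end{proposition}

\begin{proof}
Let $\psi\ne0$ lie in the $L^2$-kernel, and put $v=|\psi|^{2/3}$ and $V=4\sqrt3\,|F_A|$. The function $V$ tends to $0$ at infinity. By local elliptic estimates, so does $v$. For $\delta>0$, the function $w:=(v-\delta)_+$ is therefore Lipschitz with compact support.

Multiply the inequality of Lemma \ref{lem:kato} by $w$ and integrate. This gives
\[
 Q(w)\le\int_{\hX}Vw^2+\delta\int_{\hX}(V-s)\,w\le\int_{\hX}Vw^2+C\delta .
\]
Here $C$ is independent of $\delta$, because $(V-s)_+$ has compact support.

Define two functions on $X$ by
\[
 W(x)^2:=\sum_{y\in\pi^{-1}(x)}w(y)^2,\qquad
 \overline V(x)^2:=\frac1{|\Gamma|}\sum_{y\in\pi^{-1}(x)}V(y)^2 .
\]
The Cauchy--Schwarz inequality gives $Q(W)\le Q(w)$. Since $\Gamma$ acts freely on each fibre and preserves $V$, we have $V\le\overline V\circ\pi$. Thus
\[
 \yinv(X,[g])\,\|W\|_{L^4}^2\le Q(W)\le\int_X\overline V\,W^2+C\delta
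 \le\|\overline V\|_{L^2}\|W\|_{L^4}^2+C\delta .
\]
As $\delta\to0$, the norm $\|W\|_{L^4}\ge\|w\|_{L^4}$ stays bounded away from $0$. Hence $\yinv(X,[g])\le\|\overline V\|_{L^2}$. Finally,
\[
 \|\overline V\|_{L^2}^2=48\cdot8\pi^2\,\kappa(A)/|\Gamma|=384\pi^2\,\kappa(A)/|\Gamma|.\qedhere
\]
\end{proof}

\section{An infinite cover and its harmonic spinors}

\subsection{The cover}
Let $Z=Z_0\#\cdots\#Z_r$ be as in Theorem \ref{thm:main}, and assume $m\ge2$.

By the work of Schoen--Yau, Gromov--Lawson and Perelman, a closed oriented $3$-manifold of positive scalar curvature is a connected sum of spherical space forms and copies of $S^1\times S^2$. A finite subgroup of a free product is conjugate into a factor. So $m$ is the largest order of the fundamental group of a spherical summand of one of the $3$-manifolds involved. We may therefore assume that $Z_0=S^1\times Y_0$ and that $Y_0$ has a summand $S^3/\Gamma$, with $\Gamma\subset\SO(4)$ and $|\Gamma|=m$.

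We choose a regular cover $\hZ_i\to Z_i$ of each summand, with deck group $G_i$, together with some hypersurfaces in $Z_i$.
\begin{enumerate}
\item Suppose $Z_i$ is an $S^2$-bundle over a surface $\Sigma$ of genus $h$. Choose $h$ disjoint curves that cut $\Sigma$ into a sphere with $2h$ holes. Copies of this piece, glued along a tree, form the Schottky cover $\widehat\Sigma$. It is a planar surface with free deck group $G_i$. Let $\hZ_i\cong S^2\times\widehat\Sigma$ be the pulled-back bundle. The hypersurfaces are the preimages of the $h$ curves.
\item Suppose $Z_i=S^1\times Y_i$. Let $H_i$ be the direct product of the fundamental groups of the spherical summands of $Y_i$. Let $Y_i'\to Y_i$ be the finite cover given by the projection $\pi_1(Y_i)\to H_i$. Then $Y_i'$ is a connected sum of copies of $S^1\times S^2$, possibly $S^3$. Put $\hZ_i=\R\times Y_i'$ and $G_i=\Z\times H_i$. The hypersurface is $\{\mathrm{pt}\}\times Y_i$.
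\end{enumerate}
Form the connected sum away from these hypersurfaces. Let $\hZ\to Z$ be the regular cover with deck group $G=G_0*\cdots*G_r$. It is a connected sum of copies of the $\hZ_i$, arranged along a tree. Note that $\Gamma\subset H_0\subset G$.

A \emph{wall} is a component of the preimage in $\hZ$ of one of the chosen hypersurfaces or of one of the connected-sum spheres. We fix a metric $g$ on $Z$ and lift it to all covers.

\begin{lemma}\label{lem:cover}
\begin{enumerate}
\item[(a)] Each wall is compact and has free fundamental group. The walls cut $\hZ$ into compact pieces, and the dual graph is a locally finite tree.
\item[(b)] For each wall $N$ there is a smooth map $\rho\colon\hZ\to N$ with bounded derivative whose restriction to $N$ induces an isomorphism on $\pi_1$.
\item[(c)] $\hZ$ is spin.
\item[(d)] There is an orbifold
\[
 O=(S^4/\Gamma)\#(S^4/\Gamma_2)\#\cdots\#(S^4/\Gamma_p),\qquad|\Gamma_j|\le m,
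\]
such that every compact subset of $\hZ/\Gamma$ embeds in the smooth part of $O$, preserving orientation. Here each group acts on $S^4$ by suspending a free linear action on $S^3$, and the sums are formed at smooth points.
\item[(e)] Fix $\gamma\in\Gamma\setminus\{1\}$. There is a loop $\ell$ in $\hZ/\Gamma$ with $[\ell]^m=1$ in $\pi_1(\hZ/\Gamma)$. For compact subsets containing $\ell$, the embeddings in \textup{(d)} can be chosen to send $\ell$ to a loop representing $\gamma$ in the first summand of $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear from the construction.

(b) If $N$ is a connected-sum sphere, take $\rho$ constant. Otherwise $N$ lies in a copy of some $\hZ_i$. Collapsing everything attached to this copy gives a $G_i$-equivariant map $\hZ\to\hZ_i$. It is the identity near $N$, it is locally constant beyond the necks, and it has bounded derivative. So it suffices to define $\rho$ on $\hZ_i$.

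For $\hZ_i=\R\times Y_i'$, use the projection to $Y_i'$. For $\hZ_i\cong S^2\times\widehat\Sigma$, let $c$ be the cutting curve below $N$. Map the sphere with holes to $c$, by the natural identification near the two boundary copies of $c$ and by a constant near the other holes. Repeat this map along the bi-infinite chain of pieces through $N$ that are glued along lifts of $c$, and extend it by the constant elsewhere. Compose with a section $c\to N$. The derivative is bounded by periodicity.

(c) The manifolds $S^2\times\widehat\Sigma\subset S^2\times\R^2$ embed in $S^4$. So do the manifolds $\R\times Y_i'$, as collars of boundaries of $1$-handlebodies. Thus every compact subset of $\hZ$ embeds in a connected sum of spheres, and $w_2(\hZ)$ vanishes on every mod $2$ homology class.

(d) Put $Y=Y_0'/\Gamma$. This is a finite cover of $Y_0$, and one of its summands is the given $S^3/\Gamma$. So
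\[
 Y=(S^3/\Gamma)\#(S^3/\Gamma_2)\#\cdots\#(S^3/\Gamma_p)\#\,b(S^1\times S^2),\qquad|\Gamma_j|\le m .
\]
It bounds two orbifolds. Each is the boundary connected sum of the cones on the spherical summands with $b$ further pieces: copies of $S^1\times B^3$ in the first, and copies of $B^2\times S^2$ in the second. Their union along $Y$ is $O$, so $\R\times Y$ embeds in the smooth part of $O$.

The manifold $\hZ/\Gamma$ is obtained from $\R\times Y$ by connected sums with copies of the $\hZ_i$. A compact subset meets only finitely many of these copies, and each of them embeds in $S^4$. This proves (d).

(e) Take a loop representing $\gamma$ in the punctured summand $S^3/\Gamma$ of $\{0\}\times Y$, avoiding the necks.
\end{proof}

\subsection{Harmonic spinors}
An instanton on $\hZ$ need not be asymptotically trivial, and the number of walls at a given distance from a base point can grow exponentially. To cut the instanton off we therefore need an estimate that is linear in the curvature.

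\begin{lemma}\label{lem:flat}
Let $N$ be a closed $3$-manifold with free fundamental group, and fix a smooth metric on $U=[-3,3]\times N$. There are $\varepsilon_0,C>0$ with the following property. If $A$ is anti-self-dual on $U$ and $\varepsilon:=\|F_A\|_{L^2(U)}\le\varepsilon_0$, then on $[-1,1]\times N$ we have $A=B+a$, with $B$ flat and $|a|+|\nabla_Ba|\le C\varepsilon$.
\end{lemma}

\begin{proof}
Take a finite good cover of $N$ by small balls $U_i$. On each $(-2,2)\times U_i$, choose a trivialisation in which the connection matrix is $O(\varepsilon)$ in $C^2$. The transition functions are then $O(\varepsilon)$-close in $C^2$ to constants $c_{ij}$, and $c_{ij}c_{jk}c_{ki}=1+O(\varepsilon)$.

Fix a maximal tree in the nerve, and edge loops that form a free basis of $\pi_1(N)$. The products of the $c_{ij}$ along these loops define a representation of $\pi_1(N)$. Let $c'_{ij}$ be the constant cocycle that has this holonomy and agrees with $c_{ij}$ on the tree. The loop determined by any edge is homotopic to a word in the basis through a fixed number of triangles. Hence $c'_{ij}=c_{ij}+O(\varepsilon)$.

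After shrinking the cover, two cocycles that are $O(\varepsilon)$-close in $C^2$ are intertwined by maps that are $O(\varepsilon)$-close to $1$ in $C^2$. This is the patching construction of \cite[Proposition 3.2]{U}. Let $B$ be the flat connection defined by $c'_{ij}$.
\end{proof}

\begin{proposition}\label{prop:spinor}
Suppose that $g$ has positive scalar curvature. For every non-flat instanton $A$ on $\hZ$, the operator $D_A$ has non-trivial $L^2$-kernel.
\end{proposition}

\begin{proof}
Let $s\ge s_0>0$. Fix disjoint $G$-invariant collars $U_N\cong[-3,3]\times N$ of the walls; they have finitely many isometry types. Exhaust $\hZ$ by compact sets $K_n$ that correspond to finite subtrees of the dual tree. Each wall $N\subset\partial K_n$ is then the whole boundary of one component $T_N$ of the complement of $K_n$.

Put $\varepsilon_N=\|F_A\|_{L^2(U_N)}$. Since $A$ has finite energy,
\begin{equation}\label{eq:tail}
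 \sum_{N\subset\partial K_n}\varepsilon_N^2\longrightarrow0\qquad(n\to\infty).
\end{equation}

For large $n$ we construct a connection $A_n$ that agrees with $A$ on $K_n$ away from the boundary collars. Let $N\subset\partial K_n$, and write $A=B+a$ near $N$ as in Lemma \ref{lem:flat}. Cut $a$ off in the inner half of the collar, so that $A_n=B$ near $N$. The curvature in the cut-off region is $O(\varepsilon_N)$.

Next we extend $B$ over $T_N$. By Lemma \ref{lem:cover}(b), near $N$ the connection $B$ is isomorphic to $\rho^*B_0$ for a flat connection $B_0$ on $N$. As $\pi_1(N)$ is free and $\SU(2)$ is connected, there is a smooth path $B_t$, $t\in[0,1]$, of flat connections from $B_0$ to one with trivial holonomy. Regard this path as a connection on $[0,1]\times N$. Its curvature is $dt\wedge\dot B_t$.

Choose $\tau\colon T_N\to[0,1]$ equal to $0$ near $N$ and to $1$ outside a compact set, and define $A_n$ on $T_N$ as the pull-back by $(\tau,\rho)$. Then $\tr(F_{A_n}\wedge F_{A_n})=0$ on $T_N$. Because $d\rho$ is bounded and $d\tau$ can be taken arbitrarily small, we can also arrange $|F_{A_n}|\le1/n$ on $T_N$.

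The connection $A_n$ is trivial outside a compact set. By \eqref{eq:tail},
\[
 \frac1{8\pi^2}\int_{\hZ}\tr(F_{A_n}\wedge F_{A_n})\longrightarrow\kappa(A)>0 .
\]
The manifold $\hZ$ is complete and spin with $s\ge s_0$, so its untwisted Dirac operator is invertible. By the relative index theorem of Gromov and Lawson \cite[Theorem 4.18]{GLa}, the chiral part of $D_{A_n}$ is Fredholm, with index equal up to sign to the integral above. For large $n$ there is therefore a spinor $\psi_n$ with $D_{A_n}\psi_n=0$ and $\|\psi_n\|_{L^2}=1$.

The curvatures $F_{A_n}$ are uniformly bounded. There is also a fixed compact set $K$ outside which $\|\mathcal F_{A_n}\|_{\mathrm{op}}\le s_0/8$ for all large $n$. Integrating \eqref{eq:weitz} gives
\[
 \frac{s_0}4\le\int_{\hZ}\|\mathcal F_{A_n}\|_{\mathrm{op}}\,|\psi_n|^2\le\frac{s_0}8+C\int_K|\psi_n|^2 .
\]
So $\int_K|\psi_n|^2$ is bounded below. On each compact set, $A_n=A$ for large $n$. A subsequence of the $\psi_n$ thus converges locally smoothly to a non-zero element of the $L^2$-kernel of $D_A$.
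\end{proof}

\section{Gluing and instantons of small energy}

\subsection{An arc of instantons on the orbifold}
Since $S^3/\Gamma$ is spin, the inclusion $\Gamma\subset\SO(4)$ lifts to a homomorphism
\[
 (\beta,\alpha)\colon\Gamma\to\Spin(4)=\SU(2)\times\SU(2).
\]
Here $\beta$ and $\alpha$ are the positive and negative spinor representations. If two unit quaternions $p$ and $q$ have the same trace, then they are conjugate, and $x\mapsto pxq^{-1}$ fixes a point of $S^3$. As $\Gamma$ acts freely on $S^3$,
\begin{equation}\label{eq:traces}
 \tr\alpha(\gamma')\ne\tr\beta(\gamma')\qquad\text{for every }\gamma'\in\Gamma\setminus\{1\}.
\end{equation}

The bundle $S^-$ descends to an orbifold $\SU(2)$-bundle on $S^4/\Gamma$. Its isotropy representation is $\alpha$ at one pole, which we call $z_+$, and $\beta$ at the other pole $z_-$. Let $E\to O$ be its connected sum with the trivial bundles on the other summands. Instantons on $E$ have energy $1/m$.

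Let $\gamma$ and $\ell$ be as in Lemma \ref{lem:cover}(e). By \eqref{eq:traces}, we can fix a number $t_0$ strictly between $\tr\alpha(\gamma)$ and $\tr\beta(\gamma)$ such that
\begin{equation}\label{eq:t0}
 t_0\notin\{2\cos(2\pi j/m):j\in\Z\}.
\end{equation}

\begin{proposition}\label{prop:arc}
Let $h$ be an orbifold metric on $O$ that is flat near the singular points. There are metrics arbitrarily $C^\infty$-close to $h$ for which $E$ carries an instanton $A$ with $\tr\Hol_\ell(A)=t_0$.
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the moduli space of instantons on $E$. We show that, for a generic metric, it is a $1$-manifold with exactly two ends.

\emph{Smoothness.} The orbifold fundamental group of $O$ is $\Gamma*\Gamma_2*\cdots*\Gamma_p$. On each summand, the real cohomology in degrees $1$ and $2$ vanishes for every flat coefficient system. The Mayer--Vietoris sequence then gives
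\begin{equation}\label{eq:H2}
 H^2(O;\mathcal V)=0\qquad\text{for every flat real vector bundle }\mathcal V .
\end{equation}
A non-flat instanton that is reducible on an open set has holonomy in $\Pin^-(2)$, by unique continuation. Its curvature is then a non-zero harmonic $2$-form with values in a flat real line bundle, which contradicts \eqref{eq:H2}. So no point of $\mathcal M$ is locally reducible.

The generic metrics theorem (\cite{FU}; see \cite[Lemma 2.4]{KM} for the case of non-trivial fundamental group) now applies. After a small perturbation of $h$ away from the singular points, $\mathcal M$ is a smooth manifold of the expected dimension.

On $S^4/\Gamma$, that dimension is the dimension of the $\Gamma$-fixed part of the tangent space $\R\oplus\R^4$ to the moduli space at the standard instanton, which is $1$. Each further summand contributes $-3$ for its trivial connection and $+3$ for the gluing parameter. Hence $\dim\mathcal M=1$.

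\emph{Limits of divergent sequences.} By Uhlenbeck's theorem, a divergent sequence in $\mathcal M$ has a subsequence that bubbles. A bubble at a smooth point has energy at least $1$. A bubble at a point with isotropy group of order $m'\le m$ has energy at least $1/m'$. The total energy is $1/m<1$. So there is exactly one bubble, it lies at a singular point $z$, it carries all the energy, and the limit connection $B$ is flat.

At the singular points other than $z$, the isotropy representations of $B$ are those of $E$. A flat connection has isomorphic isotropy representations at $z_+$ and $z_-$, while $\alpha\not\cong\beta$ by \eqref{eq:traces}. Thus $z\in\{z_+,z_-\}$.

Suppose $z=z_+$. The holonomy of $B$ is then $\beta$ on $\Gamma$ and trivial on every $\Gamma_j$, which determines $B$ up to isomorphism. The bubble is a $\Gamma$-invariant instanton of energy $1$ on $\R^4$, with representation $\alpha$ at $0$ and $\beta$ at infinity. Its centre is fixed by $\Gamma$, so it is a dilate of the standard instanton.

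The lift of the $\Gamma$-action to the bubble could differ from the standard lift by a character $\chi\colon\Gamma\to\{\pm1\}$ with $\alpha\otimes\chi\cong\alpha$ and $\beta\otimes\chi\cong\beta$. But $\chi(\gamma')=-1$ would force $\tr\alpha(\gamma')=\tr\beta(\gamma')=0$, contrary to \eqref{eq:traces}. So the bubble is unique up to scale.

\emph{The ends.} We apply the gluing theorem \cite[Sections 7.2 and 7.3]{DK} equivariantly in an orbifold chart at $z_+$, as in \cite{F}. When both connections are unobstructed, it identifies the instantons near the ideal limit with a product of three factors, modulo the stabilisers of the two connections. The factors are the deformations of $B$, a small scale parameter, and the equivariant identifications of the two fibres being glued.

The standard instanton is unobstructed, and so is $B$ by \eqref{eq:H2}. Also $H^1(O;\ad B)=0$. Indeed, $B$ is trivial on all summands but the first, so the maps on $H^0$ in the Mayer--Vietoris sequence are onto.

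The equivariant identifications form a torsor under the centraliser of $\beta(\Gamma)$ in $\SU(2)$. This centraliser is the stabiliser of $B$. Only the scale remains, so $\mathcal M$ has exactly one end at $z_+$. Along this end, $\tr\Hol_\ell$ tends to $\tr\beta(\gamma)$.

In the same way $\mathcal M$ has exactly one end at $z_-$, along which $\tr\Hol_\ell$ tends to $\tr\alpha(\gamma)$.

A $1$-manifold with exactly two ends contains an arc joining them. The continuous function $\tr\Hol_\ell$ takes the value $t_0$ somewhere on this arc.
\end{proof}

\subsection{Passing to the cover}

\begin{proposition}\label{prop:existence}
For every metric $g$ on $Z$, there is a non-flat instanton of energy at most $1/m$ on $\hZ/\Gamma$.
\end{proposition}

\begin{proof}
Exhaust $\hZ/\Gamma$ by compact connected domains $L_n$ containing $\ell$, and embed each in $O$ by Lemma \ref{lem:cover}. Extend $g|_{L_n}$ to an orbifold metric on $O$ that is flat near the singular points.

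Proposition \ref{prop:arc} gives metrics $g_n$ on $L_n$ that converge locally smoothly to $g$. It also gives $g_n$-anti-self-dual connections $A_n$ on $L_n$, of energy at most $1/m$, with $\tr\Hol_\ell(A_n)=t_0$.

The space $\hZ/\Gamma$ is a manifold and $1/m<1$, so no bubbling can occur on its compact subsets. After gauge transformations, a subsequence therefore converges locally smoothly to an instanton $A$ on $\hZ/\Gamma$. It satisfies $\kappa(A)\le1/m$ and $\tr\Hol_\ell(A)=t_0$.

If $A$ were flat, then $\Hol_\ell(A)^m=1$, because $[\ell]^m=1$. This contradicts \eqref{eq:t0}.
\end{proof}

\section{Computations of the Yamabe invariant}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For $m=1$ this is Aubin's inequality, so let $m\ge2$. It suffices to consider a conformal class with positive Yamabe constant. Choose a representative $g$ with positive scalar curvature.

Pull the instanton of Proposition \ref{prop:existence} back to $\hZ$. The result is a non-flat instanton $A$ with $\kappa(A)\le1$, and $|F_A|$ is $\Gamma$-invariant. By Proposition \ref{prop:spinor}, $D_A$ has non-trivial $L^2$-kernel. Proposition \ref{prop:estimate} now gives $\yinv(Z,[g])\le8\pi\sqrt{6/m}$.
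\end{proof}

For the lower bound we need three published results.
\begin{enumerate}
\item The Yamabe constants of the standard product metrics on $S^1\times S^3$ tend to $8\sqrt6\,\pi$ as the length of the circle tends to infinity \cite{K,S}.
\item If $\yinv(X_1)$ and $\yinv(X_2)$ are positive, then $\yinv(X_1\#X_2)\ge\min\{\yinv(X_1),\yinv(X_2)\}$ \cite{K}.
\item If $X'$ is obtained from a closed $4$-manifold $X$ by surgery on a circle, then $\yinv(X')\ge\min\{\yinv(X),\Lambda_{4,1}\}$, where the universal constant satisfies $\Lambda_{4,1}\ge38.9$ \cite{ADH1,ADH2}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma'\subset\SO(4)$ act freely on $S^3$. Lifting a test function from $S^1\times S^3/\Gamma'$ to $S^1\times S^3$ multiplies its Yamabe quotient by $|\Gamma'|^{1/2}$. So (1) gives
\[
 \yinv(S^1\times S^3/\Gamma')\ge8\pi\sqrt{6/|\Gamma'|}.
\]

An $S^2$-bundle over a surface of genus $h$ bounds a $B^3$-bundle, which has one $0$-handle, $2h$ $1$-handles and one $2$-handle. It is therefore obtained from the connected sum of $2h$ copies of $S^1\times S^3$ by one surgery on a circle. This applies in particular to $S^1\times(S^1\times S^2)$.

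Similarly, $S^1\times(Y_1\#Y_2)$ is obtained from $(S^1\times Y_1)\#(S^1\times Y_2)$ by one surgery on a circle. The reason is that the product of a circle with a $1$-handle consists of a $1$-handle and a $2$-handle.

Thus $Z$ arises, by connected sums and surgeries on circles, from manifolds $S^1\times S^3/\Gamma'$ with $1\le|\Gamma'|\le m$. By (2) and (3),
\[
 \yinv(Z)\ge\min\{8\pi\sqrt{6/m},\,38.9\}.
\]
For $m\ge3$ we have $8\pi\sqrt{6/m}\le8\sqrt2\,\pi<35.6$. Together with Theorem \ref{thm:upper}, this proves the theorem.
\end{proof}

\begin{example}
If every summand of $Z$ has the form $S^1\times S^3/\Gamma'$, no surgery on a circle is needed. The formula $\yinv(Z)=8\pi\sqrt{6/m}$ then holds for all $m$, including $m=2$.
\end{example}

\begin{example}
Fix $n\ge1$ and a surface $\Sigma$ of positive genus, and put
\[
 X_p:=n(S^2\times\Sigma)\#\big(S^1\times L(p,1)\big),\qquad p\ge3 .
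\]
These manifolds all have the same rational cohomology ring, with $b_+=n$. Their Yamabe invariants $8\pi\sqrt{6/p}$ are positive, pairwise distinct, and tend to $0$.

By contrast, let $M$ be a minimal K\"ahler surface with $b_+(M)\ge2$ and $c_1^2(M)\ge0$. Then $\yinv(M\#X_p)=-4\pi\sqrt{2c_1^2(M)}$ for every $p$ \cite{IMN}.
\end{example}

\end{document}
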